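# Minkowski's question mark measure and other Gibbs measures belong to the Nevai class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A_n,B_n$ be the recurrence coefficients of the orthonormal polynomials of Minkowski's question mark measure. We prove that $|A_n-1/4|+|B_n-1/2|\ll n^{-c}$ for some $c>0$. This answers a question of Dresse and Van Assche, and confirms Mantica's conjecture in its stronger, power-law form. We also show that these deviations are $p$-summable if and only if $p>2$. The same results hold for a large class of singular Gibbs measures, including those of all piecewise analytic expanding interval maps with finitely many full branches.

## 1. Introduction and statement of results

Minkowski's question mark function is given on $\mathcal U:=[0,1]$, in terms of continued fractions, by
$$Q([a_1,a_2,\ldots])=2\sum_{k\ge1}(-1)^{k+1}2^{-(a_1+\cdots+a_k)}.$$
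It is the distribution function of the measure of maximal entropy $\nu_F$ of the Farey map. This measure has full support and is singular with respect to Lebesgue measure $\lambda$ (see Salem [19]). Kesseböhmer and Stratmann [9] described the singularity in detail. They showed that the set where $Q'=\infty$ and the set where $Q$ has no finite or infinite derivative have the same Hausdorff dimension, which lies strictly between $\dim_H(\nu_F)$ and $1$.

A complementary problem is to decide how far $\nu_F$ nevertheless behaves like a measure with a density. Salem asked whether it satisfies the conclusion of the Riemann–Lebesgue lemma, and Jordan and Sahlsten [7] proved that it does (see also [1]). In this paper we settle the corresponding problem for orthogonal polynomials.

The orthonormal polynomials of a probability measure $\mu$ with support $\mathcal U$ satisfy
$$xp_n(x)=A_{n+1}p_{n+1}(x)+B_{n+1}p_n(x)+A_np_{n-1}(x),\qquad A_n>0.$$
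The measure belongs to the *Nevai class* if
$$E_n:=|A_n-1/4|+|B_n-1/2|\longrightarrow0.$$
By Rakhmanov's theorem [18], this holds whenever $d\mu/d\lambda>0$ almost everywhere. Singular members of the class have been constructed (see for instance [11]), but these constructions do not decide whether a given singular measure belongs to it.

Dresse and Van Assche [5] asked whether $\nu_F$ is in the Nevai class. On the basis of extensive computations, Mantica [12] conjectured that it is, and that the convergence obeys a power law. Mantica and Totik [13] proved the weaker property of Ullman–Stahl–Totik regularity, $(A_1\cdots A_n)^{1/n}\to1/4$, for $\nu_F$, for the measure with distribution function $Q^{-1}$, and for a class of invariant measures of iterated function systems. Okamura [17] recently enlarged this class considerably. Regularity implies that $E_n\to0$ in the Cesàro sense, but it allows $E_n$ to stay large along a sparse sequence.

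Our main result, Theorem 6.2, proves Mantica's conjecture together with its power-law form. That is, for $\nu_F$ there exists $c>0$ such that
$$E_n\ll n^{-c}.$$
We also determine the exact summability of the deviations:
$$\sum_{n\ge1}E_n^{\,p}<\infty\quad\text{if and only if}\quad p>2.$$
Consequently, the polynomials $p_n$ have ratio asymptotics, and $p_n^2\,d\nu_F$ converges to the arcsine law at a polynomial rate.

These statements hold for every singular measure in the class introduced in Section 3. Besides $\nu_F$, this class contains:

- the measure with distribution function $Q^{-1}$;
- the Gibbs measures of the Stern–Brocot multifractal formalism of [8], [9];
- the Gibbs measures of all Hölder potentials, for all piecewise analytic expanding maps of $\mathcal U$ with finitely many full branches.

No non-linearity or non-lattice assumption is needed. In particular, the results apply to the Bernoulli measures of the doubling map, which are self-similar measures of the kind studied experimentally in [6].

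The proof runs as follows. We pass to the unit circle and bound a single recurrence coefficient by the growth of the Christoffel–Darboux kernel between the degrees $n$ and $(1+\eta)n$. We then use self-similarity to transfer this growth, locally, to degrees near $nh'$, where $h$ is an inverse branch of the dynamics in the angular coordinate. As the branch varies, the numbers $nh'$ spread out. Hence one large coefficient would force the kernel to grow at many different degrees, and an a priori estimate rules this out.

**Remark 1.1.** We make no attempt to optimise $c$. For a singular measure necessarily $c\le1/2$. Theorem 6.2 (ii) shows that every $c<1/2$ works outside a set of indices of density zero. We do not know whether these exceptional indices can be removed for $\nu_F$.

## 2. Orthogonal polynomials on the unit circle revisited

Let $\mu$ be a non-atomic probability measure with support $\mathcal U$. The function $X(t):=\sin^2(t/2)$ maps the strip $0<\operatorname{Re}t<\pi$ conformally onto $\mathbb C\setminus((-\infty,0]\cup[1,\infty))$. Its inverse $\Theta$ satisfies
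$$\Theta'=e^{V},\qquad V(x):=-\tfrac12\log(x(1-x)).$$
In particular,
$$\lambda(\Theta(Y))\ll\lambda(Y)^{1/2}\quad\text{for Borel sets }Y\subset(0,1).\tag{2.1}$$
Let $\sigma$ be the even $2\pi$-periodic measure on $\mathbb R$ with $\sigma(Y)=\mu(X(Y))/2$ for $Y\subset[0,\pi]$. We also regard $\sigma$ as a probability measure on the unit circle, with $L^2$-norm $\|\cdot\|_\sigma$. Its orthonormal polynomials $\varphi_n$ have real coefficients, and we put $\varphi_n^*(z):=z^n\varphi_n(1/z)$.

For real $N\ge0$, let $\Pi_N$ be the span of the functions $e^{ijt}$ with $j\in\mathbb Z$ and $0\le j\le N$. Define
$$K_N(\zeta):=\sum_{0\le j\le N}|\varphi_j(e^{i\zeta})|^2=\max\{|p(\zeta)|^2:p\in\Pi_N,\ \|p\|_\sigma=1\}.$$
Then $K_0=1$, the kernel is non-decreasing in $N$, and $K_N(-\bar\zeta)=K_N(\zeta)$.

We need the following classical facts (see [20, Sections 1.5, 1.7, 2.2 and 13.1]). The polynomial $\varphi_n^*$ has no zeros in the closed unit disc. With the Verblunsky coefficients $\alpha_n\in(-1,1)$ and $z=e^{i\zeta}$, we have
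$$(1-\alpha_n^2)^{1/2}\varphi_{n+1}^*(z)=\varphi_n^*(z)-\alpha_nz\varphi_n(z),\tag{2.2}$$
$$(1-|z|^2)K_n(\zeta)=|\varphi_n^*(z)|^2-|z\varphi_n(z)|^2.\tag{2.3}$$
The Bernstein–Szegő measure $\sigma_l:=|\varphi_l(e^{i\theta})|^{-2}d\theta/2\pi$ is a probability measure with Verblunsky coefficients $\alpha_0,\ldots,\alpha_{l-1},0,0,\ldots$, and $\varphi_0,\ldots,\varphi_l$ are orthonormal for it. Finally, the Geronimus relations state that for $n\ge1$,
$$\begin{aligned}16A_{n+1}^2&=(1-\alpha_{2n-1})(1-\alpha_{2n}^2)(1+\alpha_{2n+1}),\\2-4B_{n+1}&=(1-\alpha_{2n-1})\alpha_{2n}-(1+\alpha_{2n-1})\alpha_{2n-2}.\end{aligned}\tag{2.4}$$

We shall also use the following two results.

**Theorem 2.1 (Remez inequality, [2, Section 5.1]).** *There is an absolute constant $C$ with the following property. If a real trigonometric polynomial $T$ of degree at most $n$ satisfies $|T|\le1$ on $[-\pi,\pi]$ outside a set of measure $s\le\pi/2$, then $|T|\le e^{Cns}$ on $\mathbb R$.*

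**Theorem 2.2 (Killip and Simon [10]).** *Let a probability measure with support $[-2,2]$ have recurrence coefficients $\mathsf a_j,\mathsf b_j$, and let $\mathsf w$ be the density of its absolutely continuous part. Then, with the value $+\infty$ allowed,*
$$\sum_{j\ge1}\Big(\frac{\mathsf b_j^2}4+\frac{\mathsf a_j^2-1-\log \mathsf a_j^2}2\Big)=\frac1\pi\int_0^\pi\log\Big(\frac{\sin\theta}{\pi \mathsf w(2\cos\theta)}\Big)\sin^2\theta\,d\theta.$$

## 3. Gibbs measures and the growth of their kernels

Let $\mathcal A$ be a finite or countable alphabet, and let $\Omega\subset\mathbb C$ be a domain containing $\mathcal U$. For $a\in\mathcal A$, let $f_a:\Omega\to\Omega$ be holomorphic and injective, with $f_a(\mathcal U)\subset\mathcal U$. For a word $w=a_1\cdots a_k$ of length $|w|=k$, put
$$f_w:=f_{a_1}\circ\cdots\circ f_{a_k},\qquad I_w:=f_w(\mathcal U),\qquad|I_w|:=\lambda(I_w).$$
We call a non-atomic probability measure $\mu$ on $\mathcal U$ *admissible* if the following conditions hold for some such system.

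**(H1)** The intervals $I_a$ have disjoint interiors, $\sum_a|I_a|=1$, and $|I_w|\ll\rho^{|w|}$ for some $\rho\in(0,1)$.

**(H2)** For each word $w$ there is a function $\psi_w:\mathcal U\to\mathbb R$ such that $\mu(f_w(Y))=\int_Ye^{\psi_w}d\mu$ for all Borel sets $Y\subset\mathcal U$. Moreover, there are $\chi\in(0,1]$ and a non-decreasing function $g:\mathcal U\to\mathbb R$ such that, for all $w,x,x'$,
$$|\psi_w(x)-\psi_w(x')|\le|g(x)-g(x')|^\chi.$$

**(H3)** We have $\sum_a|I_a|^{1-\tau}<\infty$ for some $\tau\in(0,1)$. With $S_w:=-\log\mu(I_w)$, we also have $\sum_a|I_a|S_a^{\,s}<\infty$ for every $s\in(0,1)$.

From now on $\mu$ is admissible, and implied constants may depend on $\mu$ and on the system.

Fix a convex neighbourhood $\Omega_0$ of $\mathcal U$ with compact closure in $\Omega$, and put $\mathcal N_w:=f_w''/f_w'$. Koebe's distortion theorem and Cauchy's estimate give, uniformly in the words,
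$$|\mathcal N_w|+|\mathcal N_w'|\ll1\ \text{ and }\ |f_w'|\asymp|I_w|\ \text{ on }\Omega_0,\qquad|I_{uv}|\asymp|I_u||I_v|.\tag{3.1}$$
The cylinders $I_w$ with $|w|=k$ have disjoint interiors and total length $1$. Hence every interval in $\mathcal U$ contains a cylinder, and $\mu$ has full support.

By (H2) we have $\mu(I_{uv})\asymp\mu(I_u)\mu(I_v)$, so that $S_{a_1\cdots a_k}^{\,s}\le\sum_i(S_{a_i}+C)^s$. Together with (3.1) and (H3), this gives a constant $C_0>1$ such that
$$\sum_{|w|=k}|I_w|^{1-\tau}\le C_0^k,\qquad\sum_{|w|=k}|I_w|S_w^{\,s}\ll_sk\quad(0<s<1).\tag{3.2}$$

**Remark 3.1.** Condition (H2) holds, with $g$ linear, whenever the functions $\psi_a$ for $a\in\mathcal A$ exist and have uniformly bounded Hölder seminorms. This follows from $\psi_{uv}=\psi_u\circ f_v+\psi_v$ and the exponential contraction. In particular, the following measures are admissible.

(1) *The measure $\nu_F$.* Take the inverse branches $f_a(z)=1/(a+z)$, $a\in\mathbb N$, of the Gauss map $G$, on $\Omega=\{|z-1|<3/2\}$. Since $Q(f_a(x))=2^{1-a}-2^{-a}Q(x)$, we have $\psi_a=-a\log2$. Condition (H3) holds because $|I_a|=1/(a(a+1))$ and $S_a=a\log2$.

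(2) *The Gibbs measures used in [8], [9].* These belong to the potentials $-t\log|G'|-P(t)a_1$, where $t<1$ and $P$ is the Stern–Brocot pressure. Their conformal versions have $\psi_a(x)=-2t\log(a+x)-aP(t)$, so that $S_a\ll a$. Multiplication by a positive Hölder density preserves admissibility, which covers the invariant versions.

(3) *The measure with distribution function $Q^{-1}$.* Take $f_a(z)=2^{1-a}-2^{-a}z$. Then $\psi_w=\log|G_w'|\circ Q^{-1}$, where $G_w$ is the inverse branch of $G^{|w|}$ with digits $w$. So (H2) holds with $g=2Q^{-1}$ and $\chi=1$. Also, $|I_a|=2^{-a}$ and $S_a=\log(a(a+1))$.

(4) *Gibbs measures of Hölder potentials for finite systems.* Here the $f_a$ are real analytic on $\mathcal U$, satisfy $0<|f_a'|<1$, and have images which tile $\mathcal U$. A thin neighbourhood of $\mathcal U$ serves as $\Omega$, and (H3) is automatic.

**Lemma 3.2.** *For $n\ge2$ the following hold.*

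*(i) $\sup_{\mathbb R}\log K_n\ll n^{3/4}$.*

*(ii) For each $\varepsilon>0$, uniformly in $0\le y\le n^{-3/4}$,*
$$\int_0^\pi\log K_n(\theta+iy)\,\sin^2\theta\,d\theta\ll_\varepsilon n^\varepsilon.$$

*Proof.* On the real line, $K_n(\theta)$ is a polynomial of degree at most $n$ in $x=X(\theta)$, with $\mu$-integral $n+1$. For $t>0$, let $Y_t\subset\mathcal U$ be the set on which this polynomial exceeds $(n+1)e^t$. Then $\mu(Y_t)\le e^{-t}$.

Choose $k\ll\log n$ such that $|I_w|\le n^{-3}$ whenever $|w|=k$. Those of these cylinders which lie in $Y_t$ satisfy $S_w\ge t$. At most $2n$ others meet $Y_t$, since each of them contains a point at which the polynomial equals $(n+1)e^t$. Thus (3.2) gives
$$\lambda(Y_t)\ll_st^{-s}\log n+n^{-2}.\tag{3.3}$$
For $t=n^{3/4}$ and $s=3/4$, the corresponding set of angles has measure $\ll n^{-1/4}$, by (2.1). Theorem 2.1 now yields (i).

Integrating (3.3) over the range $0<t\ll n^{3/4}$ permitted by (i), we obtain
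$$\int_0^\pi\log K_n(\theta)\sin\theta\,d\theta\ll_sn^{1-s}\log n.$$
Taking $s$ close to $1$ proves (ii) for $y=0$. As a function of $e^{i\zeta}$, the function $\log K_n(\zeta)$ is subharmonic, and so it is bounded by its Poisson integral. The Poisson integral of $\sin^2\theta$ at radius $e^{-y}$ is $(1-e^{-2y}\cos2\theta)/2\le\sin^2\theta+y$. Hence the integral in (ii) is at most
$$\int_0^\pi\log K_n(\theta)\,(\sin^2\theta+y)\,d\theta\ll n^\varepsilon+yn^{3/4}.\qquad\square$$

## 4. Two inequalities for the Christoffel–Darboux kernel

The results of this section do not use admissibility. The first is a finite-degree variant of the estimate behind Rakhmanov's theorem, in which $\alpha_n$ is controlled by the quotients $|\varphi_n/\varphi_l|$ (see [18], [14]).

**Proposition 4.1.** *For all integers $n\ge0$ and $m\ge1$, and all $y\ge1/m$,*
$$\alpha_n^2\le8\int_{-\pi}^{\pi}\min\Big\{1,\log\frac{K_{n+m}(\theta+iy)}{K_n(\theta+iy)}\Big\}\frac{d\theta}{2\pi}.$$

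*Proof.* For $n<l\le n+m$, put $u_l:=\varphi_n^*/\varphi_l^*$. The finite Blaschke product $z\varphi_n/\varphi_n^*$ vanishes at $0$, and so it preserves Lebesgue measure on the unit circle. By (2.2) and Parseval's identity for $(1-\alpha_nz)^{-1/2}$, the mean of $|u_{n+1}|$ on the unit circle therefore equals
$$(1-\alpha_n^2)^{1/2}\sum_{j\ge0}\Big(\frac{(1/2)_j}{j!}\Big)^2\alpha_n^{2j}\le(1-\alpha_n^2)^{1/2}\sum_{j\ge0}\frac{(1/4)_j}{j!}\alpha_n^{2j}=(1-\alpha_n^2)^{1/4}.$$
Here $(\cdot)_j$ is the rising factorial, and we used $(j+\frac12)^2\le(j+\frac14)(j+1)$.

On the unit circle we have $|u_l|=|u_{n+1}|\,|\varphi_{n+1}/\varphi_l|$. The second factor has mean square $1$, because $\varphi_{n+1}$ has norm $1$ for $\sigma_l$. Subharmonicity and the Cauchy–Schwarz inequality give
$$\int_{-\pi}^\pi|u_l(e^{i\theta-y})|^{1/2}\frac{d\theta}{2\pi}\le(1-\alpha_n^2)^{1/8}\le1-\frac{\alpha_n^2}8.\tag{4.1}$$

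Now fix $z=e^{i\theta-y}$, and put $\Lambda:=K_{n+m}/K_n\ge1$, with the kernels evaluated at $\theta+iy$. By (2.3),
$$|\varphi_n^*|^2\ge(1-|z|^2)K_n,\qquad|\varphi_l^*|^2\le(1-|z|^2)K_{n+m}+|\varphi_l|^2.$$
Since $m(1-|z|^2)\ge1-e^{-2}>1/2$, it follows that
$$\frac1m\sum_l|u_l(z)|^{-2}\le\Lambda+2(\Lambda-1)\le\Lambda^3.$$
By convexity of $t\mapsto t^{-1/4}$,
$$\frac1m\sum_l|u_l(z)|^{1/2}\ge\Lambda^{-3/4}\ge1-\min\{1,\log\Lambda\}.$$
Integrating over $\theta$ and comparing with (4.1) completes the proof. $\square$

The second inequality describes how the kernel behaves under a local analytic change of variable. Localising an extremal polynomial by a rapidly decreasing factor is a standard device (compare [15]). We need a version at complex points with an exponentially small error.

**Proposition 4.2.** *Let $\zeta=\theta+iy$, where $0<20y\le R\le1$, and put $J:=[\theta-R,\theta+R]$. Let $h$ be holomorphic near the disc $|t-\theta|\le R$ and real on $J$, with $\operatorname{Re}h'>0$ and $|h'|\le d\le1/R$ on this disc. Suppose that, for some $\psi\in\mathbb R$,*
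$$\sigma(h(Y))\ge e^{\psi}\sigma(Y)\quad\text{for all Borel sets }Y\subset J.$$
*Then for every $N\ge0$ and every integer $L\ge4/R$,*
$$K_{dN+2L}(\zeta)^{1/2}\ge e^{-Ly}\,\frac{K_N(h(\zeta))^{1/2}-\Delta}{e^{-\psi/2}+\Delta},\qquad\Delta:=11Le^{-LR/3}\sup_{\mathbb R}K_N^{1/2}.$$

*Proof.* Choose $p\in\Pi_N$ with $\|p\|_\sigma=1$ and $|p(h(\zeta))|^2=K_N(h(\zeta))$. Put $P:=\sup_{\mathbb R}|p|\le\sup_{\mathbb R}K_N^{1/2}$. By the maximum principle, $|p(t)|\le P$ in the upper half-plane and $|p(t)|\le Pe^{N|\operatorname{Im}t|}$ in the lower one. On the disc, $\operatorname{Im}h(t)$ has the sign of $\operatorname{Im}t$, and $|\operatorname{Im}h(t)|\le d|\operatorname{Im}t|$.

With $M:=\lfloor LR/2\rfloor\ge2$, define
$$\Phi(t):=\Big(1-\frac{(t-\theta)^2}{R^2}\Big)^Mp(h(t)),\qquad\widehat\Phi_j:=\frac1{2\pi}\int_J\Phi(t)e^{-ijt}dt.$$
On the circle $|t-\theta|=R$, the first factor of $\Phi$ has modulus $(2|\operatorname{Im}t|/R)^M$. For $\xi\ge L$ we have
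$$\max_{v\ge0}\,(2v/R)^Me^{-\xi v}=\Big(\frac{2M}{e\xi R}\Big)^M\le e^{-M}(L/\xi)^2.$$
If $j<-L$, move the path of integration to the upper semicircle and take $\xi=-j$. If $j>dN+L$, move it to the lower semicircle and take $\xi=j-dN$. In both cases $|\widehat\Phi_j|\le Pe^{-M}(L/\xi)^2$, and the sum of all these bounds is at most $4LPe^{-M}$.

The $2\pi$-periodic extension of $\Phi\mathbf 1_J$ is continuous and has an absolutely convergent Fourier series. Therefore $q(t):=\sum_{-L\le j\le dN+L}\widehat\Phi_je^{ijt}$ satisfies
$$|q-\Phi\mathbf 1_J|\le4LPe^{-M}\le\Delta\quad\text{on }[\theta-\pi,\theta+\pi].\tag{4.2}$$
Since $h$ maps $J$ injectively onto an interval of length less than $2\pi$, the hypothesis on $\sigma$ gives $\int_J|p\circ h|^2d\sigma\le e^{-\psi}$. Hence $\|q\|_\sigma\le e^{-\psi/2}+\Delta$.

It remains to estimate $q(\zeta)$. By (4.2), we have $|q|\le2LP$ on $\mathbb R$. On the upper half-disc this gives $|q|\le2LPe^{LR}$, while $|\Phi|\le2^MP$. Thus $|q-\Phi|\le4LPe^{LR}$ there. The harmonic measure of the semicircle at $\zeta$ is $(4/\pi)\arctan(y/R)\le1/10$. By (4.2) and the two-constants theorem,
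$$|q(\zeta)-\Phi(\zeta)|\le4LP\exp\big(-\tfrac9{10}M+\tfrac1{10}LR\big)\le\Delta.$$
Finally, $|\Phi(\zeta)|=(1+y^2/R^2)^M|p(h(\zeta))|\ge K_N(h(\zeta))^{1/2}$. Using $e^{iLt}q(t)\in\Pi_{dN+2L}$ as a test function proves the assertion. $\square$

## 5. The derivatives of the inverse branches

Up to a term which does not depend on $w$, the logarithm of the derivative of $f_w$ in the angular coordinate is
$$\Psi_w(x):=\log|f_w'(x)|+V(f_w(x)),\qquad0<x<1.$$
We show that these numbers do not concentrate as $w$ varies. Fix $C_1\ge1$ with $\rho^{C_1}\le e^{-3}$. For small $\eta>0$ put $k:=\lceil C_1\log(1/\eta)\rceil$, so that
$$|I_w|\ll\eta^3\quad\text{for }w\in\mathcal A^k.\tag{5.1}$$
Let $\mathbb P$ be the probability on $\mathcal A^k$ with $\mathbb P(\{w\})=|I_w|$, and define
$$\mathcal C(x):=\sup_{t\in\mathbb R}\mathbb P\{w:|\Psi_w(x)-t|<\eta\}.$$

**Proposition 5.1.** *There exists $b\in(0,1]$ such that $\int_0^1\mathcal C\,d\lambda\ll\eta^b$ as $\eta\to0$.*

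The proof distinguishes systems which are linear in some analytic coordinate from those which are not. In the first case the spreading comes from the singularities of $V$. The second case uses uniform non-integrability in the sense of Dolgopyat [4]. Related non-concentration estimates appear in work on Fourier decay, for instance in [7] and [3].

*Proof.* Norms in this proof are supremum norms on $\mathcal U$. The chain rule gives
$$\mathcal N_{uv}=\mathcal N_v+(\mathcal N_u\circ f_v)f_v',\qquad\text{so that}\quad\|\mathcal N_{uv}-\mathcal N_v\|\ll\rho^{|v|}.\tag{5.2}$$

*Case 1: $\sup_{|u|=|v|=j}\|\mathcal N_u-\mathcal N_v\|\to0$ as $j\to\infty$.*

By (5.2), the functions $\mathcal N_w$ converge uniformly to a single function $\mathcal N$ as $|w|\to\infty$. By Montel's theorem, $\mathcal N$ extends holomorphically to $\Omega_0$. It satisfies $\mathcal N=\mathcal N_w+(\mathcal N\circ f_w)f_w'$ for every $w$. With a real primitive $W$ of $\mathcal N$, we therefore have
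$$|f_w'|=r_we^{W-W\circ f_w},$$
where the constants $r_w$ satisfy $r_{uv}=r_ur_v$ and $r_w\asymp|I_w|$. Thus
$$\Psi_w(x)=\log r_w+W(x)+(V-W)(f_w(x)).$$
The derivative of $V-W$ is meromorphic near $\mathcal U$, with poles at $0$ and $1$. So it has only finitely many zeros in $(0,1)$, each of finite order. Consequently there is $b_1\in(0,1]$ such that, uniformly in $t$, the set $\{|V-W-t|<\eta\}$ consists of boundedly many intervals, of total length $\ll\eta^{b_1}$. By (5.1), if $r_w$ is constant on a set $\mathcal W\subset\mathcal A^k$, then
$$\mathbb P\{w\in\mathcal W:|\Psi_w(x)-t|<\eta\}\ll\min\{\mathbb P(\mathcal W),\eta^{b_1}\}\le\eta^{b_1\tau}\,\mathbb P(\mathcal W)^{1-\tau}.\tag{5.3}$$

Take a finite set $\mathcal A_0\subset\mathcal A$. Put two words of $\mathcal A^k$ in the same class if each letter of $\mathcal A_0$ occurs equally often in both, and if deleting these letters leaves the same word $v$. Then $r_w$ is constant on each class. There are at most $(k+1)^{\#\mathcal A_0}$ classes for each $v$. Each has probability $\ll\binom k{|v|}r_v$, because $\sum_{|u|=k-|v|}r_u\ll1$. Summing (5.3) over the classes gives
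$$\mathcal C(x)\ll\eta^{b_1\tau}(k+1)^{\#\mathcal A_0}\Big(1+\sum_{a\notin\mathcal A_0}r_a^{1-\tau}\Big)^k.$$
By (H3), we can fix $\mathcal A_0$ so large that the right-hand side is $\ll\eta^{b_1\tau/2}$.

*Case 2: the supremum in Case 1 does not tend to zero.*

Then there are $\varepsilon_0>0$ and arbitrarily long words $u_1,u_2$ of equal length with $\|\mathcal N_{u_1}-\mathcal N_{u_2}\|>3\varepsilon_0$. By (5.2), we can fix them so long that $\|\mathcal N_{wu_i}-\mathcal N_{u_i}\|\le\varepsilon_0$ for all $w$. Choose a cylinder $I_v$ on which $|\mathcal N_{u_1}-\mathcal N_{u_2}|>3\varepsilon_0$, and put $\ell:=|u_1v|$. For all words $w,w',z$, possibly empty, and all $x\in\mathcal U$, we obtain
$$|\mathcal N_{wu_1vz}(x)-\mathcal N_{w'u_2vz}(x)|\ge\varepsilon_0|f_{vz}'(x)|\ge\varepsilon_1|I_z|,\tag{5.4}$$
with a constant $\varepsilon_1>0$.

Put $r:=\eta^{1/3}$. We claim that there is $b_2>0$ such that, uniformly in $x$ and in closed intervals $J$ of length $2r$,
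$$\mathbb P\{w:\mathcal N_w(x)\in J\}\ll\eta^{b_2}.\tag{5.5}$$
Call a word *live* if it is a suffix of some $w\in\mathcal A^k$ with $\mathcal N_w(x)\in J$. Let $\mathcal E_j$ be the set of words in $\mathcal A^k$ whose suffixes $z$ of lengths $0,\ell,\ldots,j\ell$ are all live and satisfy $\varepsilon_1|I_z|>2r$. For such a suffix $z$, (5.4) shows that $u_1vz$ and $u_2vz$ cannot both be live. By (3.1), the probability of ending in a given word $z$ is $\asymp|I_z|$. Hence there is a constant $\varepsilon_2\in(0,1)$ such that
$$\mathbb P(\mathcal E_{j+1})\le(1-\varepsilon_2)\mathbb P(\mathcal E_j)\quad\text{whenever }(j+1)\ell\le k.$$
If $\mathcal N_w(x)\in J$ but $w\notin\mathcal E_j$, then $w$ has a suffix $z$ of length at most $j\ell$ with $|I_z|\ll r$. By (3.2), this has probability $\ll r^\tau C_0^{j\ell}$. So the left-hand side of (5.5) is
$$\ll(1-\varepsilon_2)^j+r^\tau C_0^{j\ell}.$$
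Taking for $j$ the integer part of a small multiple of $\log(1/\eta)$ proves the claim.

The words for which $I_w\not\subset[\eta,1-\eta]$ have probability $\ll\eta$. For all other words, (3.1) and (5.1) give $\Psi_w'=\mathcal N_w+O(\eta^2)$ and $\Psi_w''=O(1)$. Summing over pairs of the latter words, and writing $\Gamma:=\Psi_w-\Psi_{w'}$, we have
$$\mathcal C(x)^2\ll\eta^2+\sum_{w,w'}|I_w||I_{w'}|\,\mathbf 1\{|\Gamma(x)|<2\eta\}.$$
By (5.5), for each $x$ the pairs with $|\Gamma'(x)|\le r/2$ contribute $\ll\eta^{b_2}$.

Now fix a pair. Since $\Gamma''=O(1)$, we can divide $\mathcal U$ into $O(1/r)$ intervals on each of which $\Gamma'$ varies by at most $r/4$. If such an interval contains a point with $|\Gamma'|>r/2$, then $|\Gamma'|\ge r/4$ throughout, and the part where $|\Gamma|<2\eta$ has measure $\ll\eta/r$. Thus
$$\lambda\{|\Gamma|<2\eta,\ |\Gamma'|>r/2\}\ll\eta/r^2=\eta^{1/3}.$$
It follows that $\int\mathcal C^2d\lambda\ll\eta^{b_2}+\eta^{1/3}$, and the Cauchy–Schwarz inequality finishes the proof. $\square$

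## 6. Convergence of the recurrence coefficients

**Proposition 6.1.** *For every admissible measure there exists $c>0$ such that $|\alpha_n|\ll n^{-c}$.*

*Proof.* Let $n$ be large, and put
$$\eta:=n^{-\kappa},\qquad\delta:=\eta^{\min\{b,\chi\}/7},\qquad m:=\lceil\eta n\rceil,\qquad D:=\log(K_{n+m}/K_n).$$
Let $k$ and $\mathcal C$ be associated with $\eta$ as in Section 5. The constant $\kappa\in(0,1/100]$ is fixed so small that $C_0^kn^{-\tau/100}\ll\eta$.

*Step 1: the charts.* Call $w\in\mathcal A^k$ *good* if
$$I_w\subset[\delta,1-\delta],\qquad|I_w|\ge n^{-1/100},\qquad S_w\le n^{1/2}.$$
By (5.1) and (3.2), the cylinders of the other words have total length
$$\ll\delta+\eta^3+C_0^kn^{-\tau/100}+kn^{-1/4}\ll\delta.\tag{6.1}$$
Put $\Sigma:=\Theta([\delta,1-\delta])$. For good $w$, define
$$h_w:=\pm\,\Theta\circ f_w\circ X,$$
with the sign chosen to make $h_w$ increasing on $\Sigma$. Both $X$ and $f_w\circ X$ map the complex $\delta/2$-neighbourhood of $\Sigma$ into the $\delta/2$-neighbourhood of $[\delta,1-\delta]$. On the latter set, $|V'|\ll1/\delta$ and $1\ll|e^V|\ll\delta^{-1/2}$. So $h_w$ is holomorphic on the former set, and by (3.1) it satisfies $|h_w''/h_w'|\ll1/\delta$ there.

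For $\theta\in\Sigma$ and $d:=h_w'(\theta)$, it follows that
$$\log d=\Psi_w(X(\theta))-V(X(\theta)),\qquad n^{-1/50}\le\delta|I_w|\le d\le|I_w|/\delta\le\tfrac12,\tag{6.2}$$
$$|h_w'(t)/d-1|\le\eta\quad\text{for }|t-\theta|\le\eta^2.\tag{6.3}$$
By (6.3), the map $h_w$ is injective on this disc. By Rouché's theorem, the image contains the open disc of radius $(1-\eta)d\eta^2$ about $h_w(\theta)$.

Next, put
$$\omega(\theta):=\big(g(X(\theta+\eta^2))-g(X(\theta-\eta^2))\big)^\chi.$$
Since $g$ is monotone and bounded, Jensen's inequality gives
$$\int_\Sigma\omega\,d\theta\ll\eta^{2\chi}\le\delta^2.\tag{6.4}$$
With $\psi:=\psi_w(X(\theta))$, condition (H2) and the evenness of $\sigma$ show that
$$e^{\psi-\omega(\theta)}\sigma(Y)\le\sigma(h_w(Y))\le e^{\psi+\omega(\theta)}\sigma(Y)\quad\text{for }Y\subset[\theta-\eta^2,\theta+\eta^2].\tag{6.5}$$
Moreover, $|\psi|+\omega(\theta)\le S_w+O(1)\ll n^{1/2}$.

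*Step 2: transfer of the kernel.* For good $w$, for $\zeta=\theta+iy$ with $\theta\in\Sigma$ and $y>0$, and with $d=h_w'(\theta)$, define
$$D_w(\zeta):=\log\frac{K_{(1+3\eta)dn}(\zeta)}{K_{(1-3\eta)dn}(\zeta)}.$$
Let $Z_w$ be the set of those $\zeta$ for which $1/(2m)\le yd\le4/m$. We claim that
$$D(h_w(\zeta))\le D_w(\zeta)+2\omega(\theta)+O(\eta)\quad\text{for }\zeta\in Z_w.\tag{6.6}$$
For such $\zeta$, (6.2) and (6.3) give $1/n\le y\le4n^{-0.97}$, as well as $|h_w(\zeta)-h_w(\theta)|\le8/m$ and $\operatorname{Im}h_w(\zeta)>0$. We apply Proposition 4.2 twice, with the following data.

| Map | Point | Radius $R$ | Derivative bound | $N$ | $L$ |
|---|---|---|---|---|---|
| $h_w$ | $\zeta$ | $\eta^2$ | $(1+\eta)d$ | $n+m$ | $\lceil\eta^2dn\rceil$ |
| $h_w^{-1}$ | $h_w(\zeta)$ | $d\eta^2/2$ | $((1-\eta)d)^{-1}$ | $(1-3\eta)dn$ | $\lceil\eta^2n\rceil$ |

The hypotheses follow from Step 1. By (6.5), the factors in the hypothesis on $\sigma$ are $e^{\psi-\omega(\theta)}$ and $e^{-\psi-\omega(\theta)}$, respectively.

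In both applications $LR\ge n^{0.94}/2$, so Lemma 3.2 (i) gives $\Delta\le\exp(-n^{0.9})$. As $K_N\ge1$ and $|\psi|+\omega(\theta)\ll n^{1/2}$, the terms $\Delta$ cause a relative error $O(\eta)$. The product of $L$ with the imaginary part of the point is also $O(\eta)$ in both cases. The resulting degrees satisfy
$$(1+\eta)d(n+m)+2\lceil\eta^2dn\rceil\le(1+3\eta)dn,\qquad\frac{1-3\eta}{1-\eta}\,n+2\lceil\eta^2n\rceil\le n.$$
We therefore obtain
$$\log K_{(1+3\eta)dn}(\zeta)\ge\log K_{n+m}(h_w(\zeta))+\psi-\omega(\theta)-O(\eta),$$
$$\log K_n(h_w(\zeta))\ge\log K_{(1-3\eta)dn}(\zeta)-\psi-\omega(\theta)-O(\eta).$$
Adding these inequalities proves (6.6).

*Step 3: averaging over the branches.* Fix $\zeta=\theta+iy$ with $\theta\in\Sigma$. The number $D_w(\zeta)$ is the sum of the non-negative increments $\log(K_j(\zeta)/K_{j-1}(\zeta))$ over the integers $j$ with
$$(1-3\eta)h_w'(\theta)n<j\le(1+3\eta)h_w'(\theta)n.$$
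These integers lie in $[1,n]$. By (6.2), a given $j$ occurs only if $\Psi_w(X(\theta))$ lies within $4\eta$ of $\log(j/n)+V(X(\theta))$. The words with this property have probability at most $5\,\mathcal C(X(\theta))$. Summing over $j$, the increments telescope, and we find
$$\sum_{w\text{ good}}|I_w|D_w(\zeta)\le5\,\mathcal C(X(\theta))\log K_n(\zeta).$$
Since $\min\{1,t\}\le t^{1/2}$ and $\sum_w|I_w|\le1$, this implies
$$\sum_{w\text{ good}}|I_w|\min\{1,D_w(\zeta)\}\ll\big(\mathcal C(X(\theta))\log K_n(\zeta)\big)^{1/2}.$$
On $\Sigma$ we have $\sin^2\theta\ge\delta$. Hence Proposition 5.1 gives $\int_\Sigma\mathcal C(X(\theta))\,d\theta\ll\delta^6$. Likewise, Lemma 3.2 (ii), with the fixed $\varepsilon$ for which $n^\varepsilon=1/\delta$, gives $\int_\Sigma\log K_n(\theta+iy)\,d\theta\ll\delta^{-2}$ for $0<y\le n^{-3/4}$. For these $y$, the Cauchy–Schwarz inequality yields
$$\int_\Sigma\sum_{w\text{ good}}|I_w|\min\{1,D_w(\theta+iy)\}\,d\theta\ll\delta^2.\tag{6.7}$$

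*Step 4: conclusion.* Averaging Proposition 4.1 over the height gives
$$\alpha_n^2\ll m\int_{1/m}^{2/m}\int_0^\pi\min\{1,D(\theta'+iy')\}\,d\theta'dy'.$$
By (6.1), (3.1) and (2.1), every $\theta'$ outside a set of measure $\ll\delta^{1/2}$ satisfies $X(\theta')\in f_w([2\delta,1-2\delta])$ for some good $w$. In that case $\pm\theta'=h_w(\theta_0)$, with $X(\theta_0)\in[2\delta,1-2\delta]$.

By Step 1, there is $\zeta=\theta+iy$ within distance $\eta^2$ of $\theta_0$ such that $h_w(\zeta)=\pm\theta'+iy'$. Then $\theta\in\Sigma$, and (6.3) shows that $yh_w'(\theta)$ lies between $y'/2$ and $2y'$. Thus $\zeta\in Z_w$. Since $D$ is invariant under reflection in the imaginary axis, a change of variables gives
$$\alpha_n^2\ll\delta^{1/2}+\sum_{w\text{ good}}\iint_{Z_w}\min\{1,D(h_w(\zeta))\}\;m\,|h_w'(\zeta)|^2\,d\theta\,dy.$$
On $Z_w$ we have $m|h_w'(\zeta)|^2\ll h_w'(\theta)/y\le|I_w|/(\delta y)$. We insert (6.6), enlarge each $Z_w$ to $\Sigma\times[1/n,n^{-3/4}]$, and use (6.4) and (6.7). This yields
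$$\alpha_n^2\ll\delta^{1/2}+\frac1\delta\int_{1/n}^{n^{-3/4}}(\delta^2+\eta)\frac{dy}y\ll\delta^{1/2}+\delta\log n.$$
As $\delta$ is a fixed negative power of $n$, the proposition follows. $\square$

We can now state and prove the main result.

**Theorem 6.2.** *Let $\mu$ be Minkowski's question mark measure $\nu_F$, or any other admissible measure, and let $E_n=|A_n-1/4|+|B_n-1/2|$. Then the following hold.*

*(i) There exists $c>0$ such that $E_n\ll n^{-c}$. In particular, $\mu$ belongs to the Nevai class.*

*(ii) For each $\varepsilon>0$, we have $\sum_{j\le n}E_j^2\ll_\varepsilon n^\varepsilon$.*

*(iii) We have $\sum_nE_n^{\,p}<\infty$ for every $p>2$. If $\mu$ is singular, as is the case for $\nu_F$, then $\sum_nE_n^2=\infty$.*

*Proof.* Part (i) follows from Proposition 6.1 and (2.4).

For (ii), apply Theorem 2.2 to the image of $\sigma_{2n}$ under $\theta\mapsto2\cos\theta$. Its density at $2\cos\theta$ is $(2\pi|\varphi_{2n}(e^{i\theta})|^2\sin\theta)^{-1}$. Since $\sigma_{2n}$ and $\sigma$ have the same moments up to order $2n$, its recurrence coefficients for $j\le n$ are $4A_j$ and $2-4B_j$. We have $t^2-1-\log t^2\ge(t-1)^2$ for $t>0$, and $|\varphi_{2n}(e^{i\theta})|^2\le K_{2n}(\theta)$. Hence, by Lemma 3.2 (ii),
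$$\sum_{j\le n}E_j^2\ll1+\int_0^\pi\log K_{2n}(\theta)\sin^2\theta\,d\theta\ll n^\varepsilon.$$

For $p>2$, parts (i) and (ii) give
$$\sum_{n<j\le2n}E_j^{\,p}\ll n^{\varepsilon-c(p-2)}.$$
Choosing $\varepsilon<c(p-2)$ and summing over dyadic blocks proves the first assertion of (iii). If $\mu$ is singular, the right-hand side in Theorem 2.2 is infinite for the image of $\mu$ under $x\mapsto2-4x$. By (i), the terms on the left-hand side are $\ll E_j^2$. This proves the second assertion. $\square$

The following corollary translates the theorem into asymptotics for the polynomials. Its last assertion is a further conjecture from [12].

**Corollary 6.3.** *For every admissible measure $\mu$,*
$$\lim_{n\to\infty}\frac{p_{n+1}(z)}{p_n(z)}=2z-1+2\sqrt{z^2-z}$$
*locally uniformly on $\mathbb C\setminus\mathcal U$, where $\sqrt{z^2-z}\sim z$ at infinity. Moreover, there exists $c'>0$ such that, uniformly over all $1$-Lipschitz functions $f$ on $\mathcal U$,*
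$$\int fp_n^2\,d\mu=\frac1\pi\int_0^1\frac{f(x)\,dx}{\sqrt{x(1-x)}}+O(n^{-c'}).$$
*If $x_{n,l}$ and $\lambda_{n,l}$ are the nodes and weights of the $n$-point Gaussian quadrature for $\mu$, then likewise*
$$\sum_{l=1}^n\lambda_{n,l}\,p_{n-1}(x_{n,l})^2f(x_{n,l})=\frac8\pi\int_0^1f(x)\sqrt{x(1-x)}\,dx+O(n^{-c'}).$$

*Proof.* The ratio asymptotics hold throughout the Nevai class [16].

Let $\mathcal J$ be the Jacobi matrix of $\mu$, indexed from $0$, and let $1\le r<n/2$. Let $H$ be the principal submatrix of $2\mathcal J-1$ with indices $n-r,\ldots,n+r$. Let $H_0$ be the corresponding matrix for the constant coefficients $1/4$ and $1/2$. Both are self-adjoint contractions, and $\|H-H_0\|\ll n^{-c}$.

Let $T_j,U_j$ be the Chebyshev polynomials. For $j\le r$, the integrals of $T_j(2x-1)$ against $p_n^2\,d\mu$ and against the arcsine law are the central diagonal entries of $T_j(H)$ and $T_j(H_0)$. The Chebyshev recursion gives
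$$T_j(H)-T_j(H_0)=U_{j-1}(H)(H-H_0)+2\sum_{i=1}^{j-1}U_{j-1-i}(H)(H-H_0)T_i(H_0),$$
and this matrix has norm at most $j^2\|H-H_0\|$.

By Jackson's theorem, $f-f(0)$ is within $O(1/r)$ of a polynomial of degree at most $r$ with bounded Chebyshev coefficients. The error in the first integral formula is therefore $\ll1/r+r^3n^{-c}$, and we take $r$ to be a small power of $n$.

The measure in the second formula is the spectral measure of the $n\times n$ truncation of $\mathcal J$ at its last basis vector. So the same argument applies to the indices $n-1-r,\ldots,n-1$ and the last diagonal entry, for which $H_0$ gives the moments of the semicircle law. $\square$
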